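\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\newtheorem{claim}[theorem]{Claim}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\jr}{\langle r\rangle}
\newcommand{\pJL}{p_{\mathrm{JL}}}
\newcommand{\Sym}{\mathrm{O}(m)\times\mathbb{Z}_2^k}

\begin{document}

\title[On nonradial ground states]{On nonradial ground states of the Lane-Emden and Liouville equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that for $n\geq 12$ and $p\geq \pJL(n-1)$, where $\pJL$ is the Joseph-Lundgren exponent, the equation $-\Delta u=u^p$ has positive solutions on $\R^n$ that tend to zero at infinity and are not radially symmetric about any point. Hence Gidas-Ni-Nirenberg symmetry fails for the pure power if no rate of decay is assumed. Our solutions are stable, and they come in $k$-parameter families with symmetry group $\mathrm{O}(n-k)\times\mathbb{Z}_2^k$. We obtain the same result for $-\Delta u=e^u$ in every dimension $n\geq 11$. The construction adapts the method by which Du and Haslhofer found ancient ovals with reduced symmetry.
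\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

A ground state of the Lane-Emden equation
\begin{equation}\label{LE}
-\Delta u=u^p\quad\text{in }\R^n
\end{equation}
is a positive classical solution that tends to $0$ at infinity. Likewise, by a ground state of the Liouville equation
\begin{equation}\label{Li}
-\Delta u=e^u\quad\text{in }\R^n
\end{equation}
we mean a classical solution that tends to $-\infty$ at infinity. We write both equations as $-\Delta u=f(u)$. A solution is called stable if $\int|D\varphi|^2\geq\int f'(u)\varphi^2$ for all $\varphi\in C_c^\infty(\R^n)$. Stable entire solutions are the blowup models in the regularity theory of semilinear equations, see \cite{Dupaigne}. By Farina \cite{Farina1,Farina2} and Joseph-Lundgren \cite{JL}, equation \eqref{Li} has stable solutions exactly when $n\geq 10$, and \eqref{LE} has positive stable solutions exactly when $n\geq 11$ and
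\begin{equation}
p\geq \pJL(n):=\frac{(n-2)^2-4n+8\sqrt{n-1}}{(n-2)(n-10)}.
\end{equation}

Since the work of Gidas-Ni-Nirenberg \cite{GNN}, ground states of semilinear equations have been shown to be radial in great generality. The method of moving planes needs either fast decay, or $f'\leq 0$ near the value at infinity \cite{LiNi}. For \eqref{LE} there are no positive solutions if $p<\frac{n+2}{n-2}$ \cite{GS}, and all of them are radial if $p=\frac{n+2}{n-2}$ \cite{CGS}. For larger $p$ the decay is too slow for the classical argument, and the basic result is due to Zou \cite{Zou}:

\begin{theorem}[Zou]
If $n\geq 4$ and $\frac{n+2}{n-2}<p<\frac{n+1}{n-3}$, then every positive solution of \eqref{LE} with $u(X)\leq C|X|^{-2/(p-1)}$ is radial about some point.
\end{theorem}

Guo \cite{Guo} proved symmetry for larger exponents, assuming precise asymptotics at infinity. Some condition at infinity is needed, since a radial solution in fewer variables also solves the equation in $\R^n$. Moreover, Dancer-Guo-Wei \cite{DGW} found nonradial solutions that are singular at the origin. Neither kind of example is a ground state, and two basic questions remain:

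\begin{question}\label{q1}
Is every ground state of \eqref{LE} radial about some point?
\end{question}

\begin{question}\label{q2}
Is every stable solution of \eqref{LE} or \eqref{Li}, after a rigid motion, radial in some of the variables and independent of the others?
\end{question}

To our knowledge no counterexample to either statement was known. We show that both answers are negative. To treat the two equations together, we set $\alpha=\frac{2}{p-1}$ and $A=1$ for \eqref{LE}, and $\alpha=0$ and $A=0$ for \eqref{Li}, so that $f(A)=1$. Solutions of \eqref{LE} are always assumed to be positive. The equations are invariant under the scalings
\begin{equation}
u^\lambda(X)=\lambda^\alpha u(\lambda X)\quad\text{and}\quad u^\lambda(X)=u(\lambda X)+2\log\lambda,
\end{equation}
respectively. The scale invariant radial solution $U_d$ in dimension $d$ is given by
\begin{equation}
f'(U_d(r))=\frac{K_d}{r^2},\qquad K_d:=(\alpha+2)(d-2-\alpha).
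\end{equation}
We write $n=m+k$ with $k\geq 1$, and $X=(x,y)\in\R^m\times\R^k$ and $r=|x|$. For $q\in\R^k$ we put $|q|=\sum_j|q_j|$. Our standing assumption is
\begin{equation}\label{JLcond}
2\alpha<m-2\quad\text{and}\quad K_m\leq\tfrac14(m-2)^2.
\end{equation}
This means $m\geq 11$ and $p\geq\pJL(m)$ for \eqref{LE}, and $m\geq 10$ for \eqref{Li}.

\begin{theorem}[nonradial ground states]\label{thm_main}
Assume \eqref{JLcond}. There is a $\delta>0$ such that for every $q\in(0,\infty)^k$ with $|q|<\delta$ there exists a stable ground state $u$ with the following properties:
\begin{itemize}
\item It is $\Sym$-invariant and attains its maximum $A$ only at the origin.
\item It satisfies $-u_{y_jy_j}(0)=q_j<-u_{x_1x_1}(0)$ for $1\leq j\leq k$.
\item As $\lambda\to\infty$, the rescalings $u^\lambda$ converge locally uniformly on $\{x\neq 0\}$ to the cylindrical solution $U_m(|x|)$.
\end{itemize}
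If the $q_j$ are pairwise distinct, then the group of isometries preserving $u$ is exactly $\Sym$. Two of these solutions can agree up to rigid motion and scaling only if their parameters agree up to permutation.
\end{theorem}

Taking $k=1$, we obtain the answer to Question \ref{q1} and Question \ref{q2}:

\begin{corollary}[failure of symmetry]
If $n\geq 12$ and $p\geq\pJL(n-1)$, then \eqref{LE} has a stable ground state that is not radial about any point. The same is true of \eqref{Li} for every $n\geq 11$.
\end{corollary}

For stable solutions this range is probably optimal. Indeed, \eqref{JLcond} is the condition for the cylindrical solution to be stable, and for $\pJL(n)\leq p<\pJL(n-1)$ stable solutions are expected to be radial, c.f. the survey \cite{ChanWei}. We do not address that range, nor whether $q$ determines $u$.

Under a stronger condition we can reach all Hessians between those of the cylindrical and of the radial solution:

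\begin{theorem}[arbitrary Hessians]\label{thm_ell}
Assume $2\alpha<m-2$ and $K_n<\frac14(m-2)^2$. For every $q\in(0,\infty)^k$ with $\max_jq_j\leq(1-|q|)/m$ there exists a stable $\Sym$-invariant solution with $\max u=u(0)=A$ and $-u_{y_jy_j}(0)=q_j$.
\end{theorem}

For \eqref{Li} the hypothesis reads $8(n-2)<(m-2)^2$. We make no claim about the behavior at infinity of these solutions.\\

The proofs are modeled on the construction of ancient ovals by Du-Haslhofer \cite{DH}, which builds on White \cite{White}, Haslhofer-Hershkovits \cite{HH} and Hoffman-Ilmanen-Martin-White \cite{HIMW}. Those ovals are mean curvature flows that emerge from a cylinder along its quadratic modes. They are obtained as limits of a family of approximating flows. On each face of the parameter space the family splits off a line, so the map that records the shape preserves faces and is therefore onto. In our setting, passing from large to small scales plays the role of the flow. Let $\gamma$ be the smaller root of
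\begin{equation}\label{gamma}
\gamma(m-2-\gamma)=K_m.
\end{equation}
The linearization at the cylindrical solution has the positive solution $r^{-\gamma}$, and it also has the quadratic modes
\begin{equation}
r^{-\gamma}\Big(y_j^2-\frac{r^2}{m-2\gamma}\Big).
\end{equation}
One always has $\gamma>\alpha+2$. So relative to the cylinder these modes decay at large scales and grow at small scales, which is what an oval needs. They change sign and dominate $r^{-\gamma}$ at infinity, so they are hard to prescribe by barriers. The topological argument avoids this difficulty.

In Section \ref{sec_linear}, we prove two linear estimates. The first one shows that the radial solution in $\R^m$ is stable with some room, even if equality holds in \eqref{JLcond}. The second one says that near the cylinder positive solutions of the linearized equation grow inwards at almost the rate $r^{-\gamma}$. It is in the spirit of Simon's decay lemma for Jacobi fields on minimal hypersurfaces \cite{Simon}.

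In Section \ref{sec_ground}, we solve the equation on the product of a large ball and a torus, with boundary values depending on $k$ parameters. We show that the solutions are convex in $\cos(y_j/R)$. This is our substitute for the quadratic concavity estimate from \cite{ADS,DH}. The main a priori estimate then says that smallness of $q$, which is a condition at a single point, forces the solution to be close to the cylinder at all scales. It makes the map from the boundary parameters to $q$ proper, and since this map preserves faces it is onto. Finally, we pass to the limit and prove decay in the $y$-directions.

In Section \ref{sec_ell}, we prove Theorem \ref{thm_ell} by running the argument on ellipsoids. Along the way we show that the extremal solution on these ellipsoids is unbounded. For small perturbations of a ball, unboundedness was proved by D\'avila-Dupaigne \cite{DD}.

\section{Linear estimates}\label{sec_linear}

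In this section and the next we assume \eqref{JLcond} and write $K=K_m$ and $\jr=(1+r^2)^{1/2}$. Unless stated otherwise, constants depend only on $m$, $k$ and $f$. Radial functions on $\R^m$ are identified with functions of $r$.

We use the following facts about radial solutions in $\R^m$, see \cite{JL,Wang,GNW} for \eqref{LE} and \cite{JL,Tello} for \eqref{Li}. The regular radial solution $u_0$ with $u_0(0)=A$ is entire. The other regular radial solutions are its rescalings $u_0^\lambda$, and they increase with $\lambda$. Moreover, $V_0:=f'(u_0)$ satisfies
\begin{equation}\label{V0}
r^2V_0(r)<K\quad\text{and}\quad\lim_{r\to\infty}r^2V_0(r)=K.
\end{equation}
In particular, $V_0$ is comparable to $\jr^{-2}$, and $f(u_0)$ is comparable to $\jr^{-\alpha-2}$.

For $t\in[\alpha,\alpha+2]$ we have $t(m-2-t)<K$. So this interval misses the closed interval between the roots of \eqref{gamma}, which contains $\frac{m-2}{2}>\alpha$. Hence $\alpha+2<\gamma\leq\frac{m-2}{2}$. We fix exponents $\beta$ and $\sigma$ with
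\begin{equation}\label{beta}
\alpha+2<\beta<\min\{\gamma,\alpha+4\},\qquad\sigma:=\beta-\alpha-2>0.
\end{equation}

\subsection{Comparison principles}

\begin{lemma}[stability with room]\label{lem_room}
There is a $\kappa>0$ such that for
\begin{equation}
\bar V:=V_0+\kappa\jr^{-2-\sigma}
\end{equation}
the regular radial solution of $\Delta\Phi+\bar V\Phi=0$ in $\R^m$ with $\Phi(0)=1$ satisfies $\Phi\geq c\jr^{-\gamma-1}$ for some $c>0$.
\end{lemma}

\begin{proof}
Set
\[
\mu=\min\{\gamma+1,\tfrac{m-2}{2}\},\qquad B=m-2-2\mu,\qquad s=\mu(m-2-\mu)-K.
\]
Then $B,s\geq 0$, and $s>0$ whenever $B>0$. By \eqref{V0} there is a $c_1>0$ with $r^2V_0\leq K-2c_1$ for $r\leq 1$. Choose $\nu\in(0,\sigma]$ with $B\nu\leq s$ and $\nu^2\leq c_1$, and let $\kappa=\nu^2/2$.

Consider the $C^{1,1}$ function given by $\xi(t)=e^{\nu t}$ for $t\leq 0$ and $\xi(t)=2-e^{-\nu t}$ for $t\geq 0$. For $\Psi=r^{-\mu}\xi(\log r)$ we compute
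\begin{equation}
r^{\mu+2}(\Delta\Psi+\bar V\Psi)=\xi''+B\xi'+(r^2\bar V-K-s)\xi.
\end{equation}
For $t<0$ the right hand side is at most $(\nu^2+B\nu-s-2c_1+\kappa)\xi\leq 0$. For $t>0$ we have $1\leq\xi\leq 2$, so it is at most $(B\nu-\nu^2)e^{-\nu t}-s+2\kappa e^{-\sigma t}\leq 0$.

Hence the Wronskian $r^{m-1}(\Phi'\Psi-\Phi\Psi')$, which tends to $0$ as $r\to 0$, is nondecreasing as long as $\Phi>0$. So $\Phi/\Psi$ is nondecreasing. It follows that $\Phi$ never vanishes and that $\Phi\geq\Phi(1)r^{-\mu}$ for $r\geq 1$.
\end{proof}

\begin{corollary}[comparison]\label{cor_comp}
Let $W\leq\bar V(r)$ be continuous.
\begin{enumerate}
\item The weak maximum principle holds for $\Delta+W$ on bounded domains in $\R^m\times\R^N$, and likewise on $B_R\times\mathbb{T}$ and its subdomains, where $B_R\subset\R^m$ is a ball and $\mathbb{T}$ is a flat torus.
\item If $W$ and $z\in C^2(B_R)$ are radial, $\Delta z+Wz\geq 0$ and $z(0)\geq 0$, then $z\geq z(0)\Phi$ in $B_R$.
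\end{enumerate}
\end{corollary}

\begin{proof}
Part (1) holds since $\Phi(|x|)$ is a positive supersolution. For (2), let $\Phi_W$ be the regular radial solution of $\Delta\Phi_W+W\Phi_W=0$ with $\Phi_W(0)=1$. The Wronskian argument above shows first that $\Phi_W/\Phi$ is nondecreasing, and then that $z/\Phi_W$ is nondecreasing.
\end{proof}

\subsection{Growth towards the axis}

\begin{lemma}[inward growth]\label{lem_growth}
Given $N\geq 1$ and $\beta'\in(0,\gamma)$, there are $L\geq 2$ and $\eps>0$, and for every $r_0\geq 1$ there is a $c>0$, such that the following holds. Let $r_1\geq 1$, and let $v\geq 0$ be an $\mathrm{O}(m)$-invariant solution of $\Delta v+Wv=0$ in
\[
\{(x,Y)\in\R^m\times\R^N:|x|<2r_1,\ |Y|<Lr_1\}.
\]
Suppose that $0\leq W\leq\bar V(r)$, and that
\begin{equation}\label{Wlower}
W\geq\frac{K-\eps}{r^2}\quad\text{where } r_0\leq r\leq r_1\text{ and }|Y|\leq Lr.
\end{equation}
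Then $v(0,0)\geq c\,r_1^{\beta'}v(r_1,0)$.
\end{lemma}

\begin{proof}
Pick $\beta_1\in(\beta',\gamma)$, and set $\beta_2=m-2-\beta_1>\beta_1$ and $\eps=\frac12(K-\beta_1\beta_2)>0$. Choose $L_1\geq 1$ so large that the first Dirichlet eigenvalue of $B_{L_1}\subset\R^N$ is at most $\eps$. Let $\zeta$ be the corresponding eigenfunction with $\zeta(0)=\max\zeta=1$. For $\theta\in(0,\frac14)$ to be fixed below, set $L=2L_1/\theta$.

Let $2r_0/\theta\leq\rho\leq r_1$, and rescale so that $\rho=1$. The function
\begin{equation}
\psi=\big(r^{-\beta_1}-(\theta/2)^{\beta_2-\beta_1}r^{-\beta_2}\big)\zeta(Y)
\end{equation}
is nonnegative in $\Omega=\{\theta/2<r<1,\ |Y|<L_1\}$. The bound \eqref{Wlower} applies in $\Omega$, so
\[
\Delta\psi+W\psi\geq(W-\beta_1\beta_2r^{-2}-\eps)\psi\geq 0.
\]
On $\partial\Omega$ the function $\psi$ vanishes except at $r=1$, where $\psi\leq 1$. Since $0\leq W\leq Cr^{-2}$, the Harnack inequality gives $v\geq c_0v(1,0)$ on $\{r=1,\ |Y|\leq L_1\}$, with $c_0>0$ independent of $\theta$. Hence $v\geq c_0v(1,0)\psi$ in $\Omega$ by Corollary \ref{cor_comp} (comparison). Evaluating at $r=\theta$ and undoing the rescaling, we get
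\begin{equation}
v(\theta\rho,0)\geq c_0(1-2^{\beta_1-\beta_2})\,\theta^{-\beta_1}v(\rho,0)\geq\theta^{-\beta'}v(\rho,0),
\end{equation}
provided $\theta$ is fixed small enough.

Starting from $r_1$ and iterating, we reach a radius $\rho'\in[1,2r_0/\theta]$ with $v(\rho',0)\geq(r_1/\rho')^{\beta'}v(r_1,0)$. Since $W$ is bounded, the Harnack inequality gives $v(0,0)\geq c(r_0)v(\rho',0)$. The assertion follows.
\end{proof}

\section{Nonradial ground states}\label{sec_ground}

We now prove Theorem \ref{thm_main} (nonradial ground states). For large $R$, let $D_R=B_R\times(\R/2\pi R\mathbb{Z})^k$, where $B_R\subset\R^m$. Given $a\in[0,\infty)^k$, we look for a function $u$ and a number $b$ such that
\begin{equation}\label{approx}
\begin{cases}
-\Delta u=f(u)&\text{in }D_R,\\
u=b-\sum_{j}a_jR^2\big(1-\cos(y_j/R)\big)&\text{on }\partial D_R,\\
u(0)=A.
\end{cases}
\end{equation}

\begin{definition}[admissible solutions]
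A solution $u\in C^\infty(\overline{D}_R)$ of \eqref{approx} is \emph{admissible} if it is $\Sym$-invariant and satisfies $f'(u)\leq\bar V(r)$.
\end{definition}

For an admissible solution we write $u=u(r,y)$ and $\mathcal{L}=\Delta+f'(u)$. By Corollary \ref{cor_comp} (comparison), $\mathcal{L}$ obeys the maximum principle. Since $u$ is even and periodic in $y_j$, the function
\begin{equation}
h_j:=\frac{-u_{y_j}}{R\sin(y_j/R)}
\end{equation}
extends smoothly to $\overline{D}_R$, with $h_j(r,0)=-u_{y_jy_j}(r,0)$. We set
\begin{equation}
q_j:=h_j(0,0)\quad\text{and}\quad H(r):=\sum_jh_j(r,0).
\end{equation}
On the central slice $\{y=0\}$ the equation becomes
\begin{equation}\label{slice}
-\Delta_xu(r,0)=f(u(r,0))-H(r).
\end{equation}

\subsection{A priori estimates}

\begin{lemma}[quadratic convexity]\label{lem_convex}
Every admissible solution satisfies
\begin{equation}\label{hbounds}
\frac{a_j}{2}\leq h_j\leq a_j\frac{\Phi(r)}{\Phi(R)},
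\end{equation}
and $h_j$ is nonincreasing in each variable $y_i\in[0,\pi R]$. Moreover,
\begin{equation}\label{ubounds}
u_0(r)-\tfrac12H(r)|y|^2\leq u(r,y)\leq u(r,0).
\end{equation}
Here $|y|$ denotes the Euclidean norm.
\end{lemma}

\begin{proof}
Write $S=R\sin(y_j/R)$. In the region $\{0<y_j<\pi R\}$ we have $\mathcal{L}(-u_{y_j})=0$. The function $-u_{y_j}$ vanishes at $y_j=0$ and $y_j=\pi R$, and equals $a_jS$ at $r=R$. The nonnegative subharmonic function $\frac12a_jS(1+r^2/R^2)$ is a subsolution with the same boundary values, and $a_jS\Phi(r)/\Phi(R)$ is a supersolution with the same boundary values. This gives \eqref{hbounds}.

For $i\neq j$, in the region $\{0<y_i,y_j<\pi R\}$ we have
\begin{equation}
\mathcal{L}u_{y_iy_j}=-f''(u)u_{y_i}u_{y_j}\leq 0.
\end{equation}
The function $u_{y_iy_j}$ vanishes on the boundary of this region, by the symmetries and because the boundary values in \eqref{approx} are a sum of functions of one variable. Hence $u_{y_iy_j}\geq 0$, which means that $h_j$ is nonincreasing in $y_i$.

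For $i=j$, consider
\[
v:=u_{y_jy_j}-R^{-1}\cot(y_j/R)\,u_{y_j}=-S\,\partial_{y_j}h_j.
\]
It vanishes on the boundary of $\{0<y_j<\pi R\}$. Using $\mathcal{L}u_{y_j}=0$ and $\mathcal{L}u_{y_jy_j}=-f''(u)u_{y_j}^2$, we compute
\begin{equation}
\mathcal{L}v-\frac{2}{S^2}v=-f''(u)u_{y_j}^2\leq 0.
\end{equation}
Hence $v\geq 0$,so $h_j$ is nonincreasing in $y_j$ as well.

In particular $0\leq h_j(r,y)\leq h_j(r,0)$. Integrating in $y$ yields
\[
u(r,0)-\tfrac12H(r)|y|^2\leq u(r,y)\leq u(r,0).
\]
Finally, by \eqref{slice} the function $z:=u(\cdot,0)-u_0$ satisfies
\begin{equation}\label{zeq}
\Delta z+Wz=H\geq 0,\qquad z(0)=0,
\end{equation}
where the difference quotient $W$ of $f$ lies between $V_0$ and $f'(u(\cdot,0))$. So $z\geq 0$ by Corollary \ref{cor_comp} (comparison). This proves \eqref{ubounds}.
\end{proof}

To use the Harnack inequality across $\{y_j=0\}$, we add two dimensions. We regard $-u_{y_j}/y_j$ as a function $\hat h_j$ of $(x,Y)\in\R^m\times\R^{k+2}$, by reading $y_j$ as the length of a vector in $\R^3$. For $|Y|<\pi R$ this function is smooth and nonnegative, it solves
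\begin{equation}\label{lift}
\Delta\hat h_j+f'(u)\hat h_j=0,
\end{equation}
and $\hat h_j(r,0)=h_j(r,0)$.

\begin{proposition}[cylindrical estimate]\label{prop_cyl}
There are $\delta>0$ and $C,R_0<\infty$ such that every admissible solution with $R\geq R_0$ and $|q|\leq\delta$ satisfies
\begin{equation}\label{cyl}
H(r)\leq C|q|\jr^{-\beta}\quad\text{and}\quad u(r,0)\leq u_0(r)+C|q|\jr^{2-\beta}.
\end{equation}
Moreover,
\begin{equation}\label{strict}
f'(u)\leq V_0+\tfrac{\kappa}{2}\jr^{-2-\sigma},
\end{equation}
and $u\geq u_0(R)/2$ in the case of \eqref{LE}, and $u\geq u_0(R)-1$ in the case of \eqref{Li}.
\end{proposition}

\begin{proof}
Let $L$ and $\eps$ be given by Lemma \ref{lem_growth} (inward growth) for $\beta'=\beta$ and $N=k+2$, and set $R_0=2L$. By \eqref{V0} and since $\beta-2>\alpha$, we can fix $r_0\geq 1$ and $\eta>0$ such that
\begin{equation}\label{eta}
f'\big(u_0(r)-\tfrac12\eta L^2r^{2-\beta}\big)\geq\frac{K-\eps}{r^2}\quad\text{for }r\geq r_0.
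\end{equation}

\begin{claim}\label{claim}
There is a $C_1<\infty$ such that if $r_1\leq R/L$ and $H\leq\eta\jr^{-\beta}$ on $[0,r_1]$, then $H(r_1)\leq C_1|q|\langle r_1\rangle^{-\beta}$.
\end{claim}

\begin{proof}[Proof of Claim \ref{claim}]
For $r_1\leq 1$ this is the Harnack inequality for \eqref{lift}. For $r_1\geq 1$, by \eqref{ubounds} and \eqref{eta} the potential $W=f'(u)$ satisfies \eqref{Wlower}. So Lemma \ref{lem_growth} applies to $\hat h_j$ and gives $q_j\geq c\,r_1^\beta h_j(r_1,0)$. Now sum over $j$.
\end{proof}

We may assume that $C_1\geq 1$, and we choose $\delta<\eta/C_1$. Then $H(0)=|q|<\eta$, and by the claim there is no first radius $r_1\leq R/L$ at which $H$ reaches $\eta\jr^{-\beta}$. Hence the conclusion of the claim holds for all $r_1\leq R/L$. For $R/L\leq r\leq R$ we have $\Phi(r)\leq C\Phi(R)$ by the Harnack inequality, so \eqref{hbounds} yields
\[
H(r)\leq C|a|\leq 2CH(R/L).
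\]
This proves the first estimate in \eqref{cyl}.

Next, let $\psi=V_0^{(\beta-2)/2}$, which is comparable to $\jr^{2-\beta}$. Up to a constant factor, $\psi$ equals $u_0^{(\beta-2)/\alpha}$ or $e^{(\beta-2)u_0/2}$, so in both cases it is a convex function of $u_0$. Dropping the gradient term in $\Delta\psi$ and using \eqref{beta}, we get
\begin{equation}
\Delta\psi+V_0\psi\geq\Big(1-\frac{\beta-2}{\alpha+2}\Big)V_0\psi\geq c\jr^{-\beta}.
\end{equation}
On the other hand, since $z\geq 0$ and $f$ is convex, \eqref{zeq} gives $\Delta z+V_0z\leq H$. So for large $C$ the function $C|q|\psi-z$ is a subsolution of $\Delta+V_0$ that is nonnegative at the origin. By Corollary \ref{cor_comp} (comparison) it is nonnegative everywhere. This proves the second estimate in \eqref{cyl}.

Together with \eqref{ubounds}, it follows that $f'(u)\leq V_0(1+C\delta\jr^{-\sigma})$. After decreasing $\delta$, this gives \eqref{strict}. Finally, $|a|=H(R)\leq C\delta R^{-\beta}$ and $b\geq u_0(R)$, so $u\geq u_0(R)-C\delta R^{-\alpha-\sigma}$ on $\partial D_R$. Since $u$ is superharmonic, the lower bounds follow after decreasing $\delta$ once more.
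\end{proof}

\subsection{The Hessian map}

Fix $\delta$ as in Proposition \ref{prop_cyl} (cylindrical estimate).

\begin{proposition}[prescribing the Hessian]\label{prop_onto}
For every $R\geq R_0$ and every $q^*\in[0,\infty)^k$ with $|q^*|<\delta$, there are $a\in[0,\infty)^k$ and an admissible solution of \eqref{approx} with $q=q^*$.
\end{proposition}

\begin{proof}
For given $a$ there is at most one admissible solution. Indeed, the difference of two of them solves $\Delta z+Wz=0$ with $W\leq\bar V$, is constant on $\partial D_R$, and vanishes at the origin. So it vanishes identically by the strong maximum principle.

Let $\mathcal{U}\subset[0,\infty)^k$ be the set of all $a$ for which an admissible solution exists and satisfies $|q|<\delta$. It contains $0$, with solution $u_0(|x|)$. For $a\in\mathcal{U}$, the Dirichlet problem for $\mathcal{L}$ is uniquely solvable, and its solution with boundary value $1$ is positive at the origin. So by the implicit function theorem, applied to invariant functions, we can solve \eqref{approx} for all nearby parameters. Thanks to \eqref{strict}, the new solutions are admissible. Hence $\mathcal{U}$ is relatively open in $[0,\infty)^k$, and $a\mapsto q(a)$ is continuous on $\mathcal{U}$.

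This map is proper as a map into $\mathcal{B}:=\{q\in\R^k:|q|<\delta\}$. To see this, let $a^i\in\mathcal{U}$ with $|q(a^i)|\leq\delta'<\delta$. By \eqref{hbounds} the $a^i$ are bounded. By Proposition \ref{prop_cyl} (cylindrical estimate) the solutions take values in a fixed compact interval on which $f$ is smooth. So by elliptic estimates a subsequence converges smoothly to an admissible solution with $|q|\leq\delta'$.

Moreover, the map preserves faces, since by \eqref{hbounds} we have
\begin{equation}\label{faces}
\tfrac12a_j\leq q_j(a)\leq a_j/\Phi(R).
\end{equation}
We can therefore extend it by reflections. Namely, the set
\[
\widetilde{\mathcal{U}}=\{a\in\R^k:(|a_1|,\ldots,|a_k|)\in\mathcal{U}\}
\]
is open, and $G_j(a)=\operatorname{sgn}(a_j)\,q_j(|a_1|,\ldots,|a_k|)$ defines a continuous proper map $G:\widetilde{\mathcal{U}}\to\mathcal{B}$. By \eqref{faces} we have $G(a)\cdot a>0$ for $a\neq 0$. So the origin is the only zero of $G$, and the linear homotopy to the identity shows that its local degree is $1$. The degree of a proper map is constant on the connected set $\mathcal{B}$, so $G$ is onto. This proves the proposition.
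\end{proof}

Now fix $q\in(0,\infty)^k$ with $|q|<\delta$, and take the solutions from Proposition \ref{prop_onto} along a sequence $R\to\infty$. By \eqref{ubounds} and \eqref{cyl} they are locally uniformly bounded. So a subsequence converges locally smoothly to an entire solution $u$ with $u(0)=A$ and $-u_{y_jy_j}(0)=q_j$. In the case of \eqref{LE}, the limit is positive by the strong maximum principle.

The limit is $\Sym$-invariant and satisfies $f'(u)\leq\bar V$, as well as \eqref{slice}, \eqref{ubounds} and \eqref{cyl}. We now have $h_j=-u_{y_j}/y_j$. This function is nonincreasing in each $|y_i|$, and its lift solves \eqref{lift} on all of $\R^{n+2}$. In particular, $h_j>0$ everywhere.

\subsection{Decay at infinity}

It remains to rule out that $u$ levels off along the axis $\{x=0\}$.

\begin{proposition}[decay]\label{prop_decay}
The limit $u$ is a ground state.
\end{proposition}

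\begin{proof}
We have to show that $f(u)\to 0$ at infinity. By \eqref{ubounds} and \eqref{cyl}, this holds as $r\to\infty$, uniformly in $y$. Let $e_j$ be the unit vector in the $y_j$-direction. Since $u$ is nonincreasing in each $|y_i|$, it is enough to show for each $j$ that $f(u(\cdot+te_j))\to 0$ locally uniformly as $t\to\infty$.

Suppose that this fails for some $j$. Since $u$ is bounded above, the Harnack inequality and elliptic estimates show that $u(\cdot+te_j)$ converges locally smoothly to a solution $\bar u\leq u$, which is positive in the case of \eqref{LE}. This solution does not depend on $y_j$. Write $y'$ for the remaining $y$-variables.

We first bound the potential from below. Since $\bar u$ is maximal in $y$ at $y=0$, we have $-\Delta_x\bar u(r,0)\leq f(\bar u(r,0))$. Let $u_1\leq u_0$ be the regular radial solution in $\R^m$ with $u_1(0)=\bar u(0)$. Arguing as for \eqref{zeq}, we get $\bar u(r,0)\geq u_1(r)$. For $i\neq j$ the bound $h_i(r,y)\leq h_i(r,0)$ passes to $\bar u$. Together with \eqref{cyl}, this gives
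\begin{equation}\label{ubar}
u(r,y)\geq\bar u(r,y)\geq u_1(r)-C\jr^{-\beta}|y'|^2.
\end{equation}
Fix $\beta'\in(\gamma-1,\gamma)$, and let $L$ and $\eps$ be given by Lemma \ref{lem_growth} (inward growth) with $N=k$. Since $r^2f'(u_1)\to K$ and $\beta-2>\alpha$, by \eqref{ubar} there is an $r_0\geq 1$ such that
\[
f'(u)\geq\frac{K-\eps}{r^2}\quad\text{whenever }r\geq r_0\text{ and }|y'|\leq Lr,
\]
regardless of the value of $y_j$. For $t\geq L$ we can thus apply the lemma to $v(x,Y)=-u_{y_j}(x,te_j+Y)$ with $r_1=t/L$. This yields
\begin{equation}\label{axis}
-u_{y_j}(0,te_j)\geq c\,t^{\beta'+1}h_j(t/L,te_j),
\end{equation}
where from now on $c>0$ may depend on $u$, but not on $t$.

Next, we bound $h_j$ from below. Since $\hat h_j$ is maximal in $Y$ at $Y=0$, equation \eqref{lift} gives $\Delta_xh_j+f'(u)h_j\geq 0$ on the central slice. By Corollary \ref{cor_comp} (comparison) and Lemma \ref{lem_room} (stability with room), we infer that
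\begin{equation}
h_j(r,0)\geq q_j\Phi(r)\geq c\jr^{-\gamma-1}.
\end{equation}
The Harnack inequality for \eqref{lift}, applied at scale $t$ and away from the axis, gives $h_j(t/L,te_j)\geq c\,h_j(t/L,0)$. Plugging this into \eqref{axis}, we obtain
\begin{equation}
-u_{y_j}(0,te_j)\geq c\,t^{\beta'-\gamma}.
\end{equation}
Since $\beta'-\gamma>-1$, it follows that $u(0,te_j)\to-\infty$. This contradicts $u(0,te_j)\geq\bar u(0)$.
\end{proof}

\subsection{Conclusion of the proof}

\begin{proof}[Proof of Theorem \ref{thm_main}]
By Proposition \ref{prop_decay} (decay), the solution $u$ is a ground state. It is stable, since $f'(u)\leq\bar V$ and $\Phi(|x|)$ is a positive solution of $\Delta\Phi+\bar V\Phi=0$ on $\R^n$. By \eqref{ubounds} and \eqref{cyl} we have
\begin{equation}
|u(r,y)-u_0(r)|\leq C\jr^{-\beta}(\jr^2+|y|^2).
\end{equation}
Hence $u^\lambda-u_0^\lambda=O(\lambda^{-\sigma})$ on compact subsets of $\{x\neq 0\}$, and $u^\lambda\to U_m(|x|)$ by \eqref{V0}.

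After decreasing $\delta$, we have $H(r)<f(u_0(r))\leq f(u(r,0))$. So by \eqref{slice} the function $u(r,0)$ is strictly decreasing. Since $h_j>0$, the origin is the only maximum point of $u$. The Hessian $-D^2u(0)$ is diagonal, with $m$ entries equal to $(1-|q|)/m$ and the remaining entries equal to $q_1,\ldots,q_k$. If $\delta<1/(m+1)$, then $q_j<(1-|q|)/m$.

An isometry that preserves $u$ fixes the origin and preserves this Hessian. If the $q_j$ are distinct, it therefore lies in $\Sym$. Finally, if two of our solutions agree up to rigid motion and scaling, then the scaling is trivial because both have maximum $A$. So their Hessians at the origin have the same eigenvalues. This completes the proof.
\end{proof}

\section{Ellipsoids}\label{sec_ell}

In this final section we prove Theorem \ref{thm_ell} (arbitrary Hessians). Its hypothesis implies \eqref{JLcond}. For $a\in(0,1]^k$ we consider the ellipsoid
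\begin{equation}
E^a=\Big\{|x|^2+\sum_ja_jy_j^2<1\Big\}
\end{equation}
and the problem
\begin{equation}\label{gelfand}
-\Delta u=\lambda f(u)\ \text{ in }E^a,\qquad u=A\ \text{ on }\partial E^a.
\end{equation}
We recall the following from \cite{CR}, see also \cite{Dupaigne}. There is a $\lambda^*\in(0,\infty)$ such that \eqref{gelfand} has a minimal classical solution $u_\lambda$ for $0<\lambda<\lambda^*$, and no classical solution for $\lambda>\lambda^*$. The solution $u_\lambda$ is the only stable one. It depends smoothly on $\lambda$ with $\partial_\lambda u_\lambda>0$ in $E^a$, and the linearized operator has positive first Dirichlet eigenvalue. In particular, $u_\lambda$ is $\Sym$-invariant. The limit of $u_\lambda$ as $\lambda\to\lambda^*$ is called the extremal solution.

\begin{lemma}[Hardy bound]\label{lem_hardy}
The solution $u=u_\lambda$ is nonincreasing in $r$ and in each $|y_j|$, and satisfies
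\begin{equation}\label{hardy}
0\leq-u_{y_jy_j}(r,0)\leq-\frac{u_r(r,0)}{r}\quad\text{and}\quad\lambda f'(u)\leq\frac{K_n}{r^2}.
\end{equation}
Moreover, $u_\lambda(0)\to\infty$ as $\lambda\to\lambda^*$.
\end{lemma}

\begin{proof}
The functions $-u_{x_1}$, $-u_{y_j}$ and $x_1u_{y_j}-y_ju_{x_1}$ solve the linearized equation. Consider them on $\{x_1>0\}$, $\{y_j>0\}$ and $\{x_1,y_j>0\}$, respectively. They vanish on the flat parts of the boundary. On $\partial E^a$ they are nonnegative, since there $Du$ is a negative multiple of $(x,a_1y_1,\ldots,a_ky_k)$ and $a_j\leq 1$. So they are nonnegative by the maximum principle. This gives the monotonicity and the first estimate in \eqref{hardy}.

It follows that $w(r)=u(r/\sqrt\lambda,0)$, viewed as a radial function on a ball in $\R^n$, satisfies $-\Delta w\geq f(w)$. We show that $w<U_n$ by a comparison argument as in Brezis-V\'azquez \cite{BV}. If $w(r_1)\geq U_n(r_1)$, then $\varphi=(U_n-w)_+$ is a nonzero element of $H^1_0(B_{r_1})$, where $B_{r_1}\subset\R^n$ and we used $2\alpha+2<n$. By strict convexity of $f$,
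\begin{equation}
\int|D\varphi|^2\leq\int\big(f(U_n)-f(w)\big)\varphi<K_n\int\frac{\varphi^2}{|X|^2}.
\end{equation}
This contradicts Hardy's inequality in $\R^n$. Since $u(r,y)\leq u(r,0)$, the second estimate in \eqref{hardy} follows.

By Hardy's inequality in $\R^m$, and since $r<1$ on $E^a$, the first eigenvalue of the linearized operator is now at least $\frac14(m-2)^2-K_n>0$ for all $\lambda<\lambda^*$. If $u_\lambda$ stayed bounded, the implicit function theorem would continue the branch beyond $\lambda^*$. This is impossible.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_ell}]
Fix $M>A$. By Lemma \ref{lem_hardy} (Hardy bound), for each $a\in(0,1]^k$ there is a unique $\lambda$ with $u_\lambda(0)=M$. By the implicit function theorem, this solution $u$ depends continuously on $a$. We consider the Hessian ratio map
\begin{equation}
\omega:(0,1]^k\to[0,1]^k,\qquad\omega_j(a)=\frac{u_{y_jy_j}(0)}{u_{x_1x_1}(0)}.
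\end{equation}
It is well defined and continuous, since \eqref{hardy} gives $-u_{x_1x_1}(0)\geq\lambda f(M)/n$. If $a_j=1$, then $\omega_j=1$ by symmetry.

\begin{claim}[degenerate faces]\label{claim_face}
As $a_j\to 0$ we have $\omega_j(a)\to 0$, uniformly in the other parameters.
\end{claim}

\begin{proof}[Proof of Claim \ref{claim_face}]
By the maximum principle,
\begin{equation}\label{barrier}
0\leq u-A\leq\frac{\lambda f(M)}{2m}\Big(1-|x|^2-\sum_ia_iy_i^2\Big).
\end{equation}
Together with \eqref{hardy}, this bounds $\lambda$ from above and away from zero in terms of $M$. So along any sequence with $a_j\to 0$, a subsequence of the solutions converges locally smoothly to a bounded solution $u$ on a domain that is invariant in the $y_j$-direction. By \eqref{barrier}, the limit takes the boundary value $A$ continuously.

For any $t$, the function $z=u(\cdot+te_j)-u$ is bounded, vanishes on the boundary, and solves $\Delta z+Wz=0$ with $W\leq K_n/r^2$. Since $K_n<\frac14(m-2)^2$ and $r<1$, for small $\eps>0$ the function
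\[
\Psi=r^{-(m-2)/2}\prod_i\cosh(\eps y_i)
\]
is a strict supersolution. The ratio $z/\Psi$ tends to zero at the axis, at the boundary and at infinity, so $z=0$. Hence the limit is independent of $y_j$, which proves the claim.
\end{proof}

Given $q$ as in the theorem, set $\omega_j^*=mq_j/(1-|q|)\in(0,1]$. For small $a_*>0$, the function $\omega_j-\omega_j^*$ is negative on the face $\{a_j=a_*\}$ of the cube $[a_*,1]^k$, and nonnegative on the opposite face. So by the Poincar\'e-Miranda theorem there is an $a$ with $\omega(a)=\omega^*$.

We rescale the corresponding solution so that it solves $-\Delta u=f(u)$ with $u(0)=A$. It is then defined on a dilate $R_ME^a$, which contains the ball of radius $R_M$, and it satisfies $f'(u)\leq K_n/r^2$. Its Hessian at the origin has trace $-1$ and ratios $\omega^*$, so $-u_{y_jy_j}(0)=q_j$. Its boundary value $b_M$ satisfies $f(b_M)\to 0$ as $M\to\infty$.

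On the central slice, \eqref{zeq} holds with a bounded potential $W\leq K_n/r^2$. By Hardy's inequality, the regular radial solution of $\Delta+W$ has no zero. So the Wronskian argument from Corollary \ref{cor_comp} (comparison) gives $u(r,0)\geq u_0(r)$. In particular $u_0(R_M)\leq b_M$, and hence $R_M\to\infty$.

Since $u\leq u(0)=A$, the Harnack inequality and elliptic estimates allow us to pass to a locally smooth limit along a sequence $M\to\infty$. The limit is an entire $\Sym$-invariant solution with the prescribed Hessian. It satisfies $f'(u)\leq K_n/r^2$, so it is stable by Hardy's inequality in $\R^m$. This proves the theorem.
\end{proof}

\begin{thebibliography}{HIMW19}

\bibitem[ADS20]{ADS} S.~Angenent, P.~Daskalopoulos, and N.~Sesum, \emph{Uniqueness of two-convex closed ancient solutions to the mean curvature flow}, Ann. of Math. 192 (2020).

\bibitem[BV97]{BV} H.~Brezis and J.~L.~V\'azquez, \emph{Blow-up solutions of some nonlinear elliptic problems}, Rev. Mat. Univ. Complut. Madrid 10 (1997).

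\bibitem[CGS89]{CGS} L.~Caffarelli, B.~Gidas, and J.~Spruck, \emph{Asymptotic symmetry and local behavior of semilinear elliptic equations with critical Sobolev growth}, Comm. Pure Appl. Math. 42 (1989).

\bibitem[CW18]{ChanWei} H.~Chan and J.~Wei, \emph{On De Giorgi's conjecture: recent progress and open problems}, Sci. China Math. 61 (2018).

\bibitem[CR75]{CR} M.~Crandall and P.~Rabinowitz, \emph{Some continuation and variational methods for positive solutions of nonlinear elliptic eigenvalue problems}, Arch. Rational Mech. Anal. 58 (1975).

\bibitem[DGW12]{DGW} E.~N.~Dancer, Z.~Guo, and J.~Wei, \emph{Non-radial singular solutions of the Lane-Emden equation in $\R^N$}, Indiana Univ. Math. J. 61 (2012).

\bibitem[DD07]{DD} J.~D\'avila and L.~Dupaigne, \emph{Perturbing singular solutions of the Gelfand problem}, Commun. Contemp. Math. 9 (2007).

\bibitem[DH21]{DH} W.~Du and R.~Haslhofer, \emph{On uniqueness and nonuniqueness of ancient ovals}, arXiv preprint (2021).

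\bibitem[Dup11]{Dupaigne} L.~Dupaigne, \emph{Stable solutions of elliptic partial differential equations}, Chapman \& Hall/CRC, 2011.

\bibitem[Far07a]{Farina1} A.~Farina, \emph{On the classification of solutions of the Lane-Emden equation on unbounded domains of $\R^N$}, J. Math. Pures Appl. 87 (2007).

\bibitem[Far07b]{Farina2} A.~Farina, \emph{Stable solutions of $-\Delta u=e^u$ on $\R^N$}, C. R. Math. Acad. Sci. Paris 345 (2007).

\bibitem[GNN81]{GNN} B.~Gidas, W.-M.~Ni, and L.~Nirenberg, \emph{Symmetry of positive solutions of nonlinear elliptic equations in $\R^n$}, Adv. in Math. Suppl. Stud. 7A (1981).

\bibitem[GS81]{GS} B.~Gidas and J.~Spruck, \emph{Global and local behavior of positive solutions of nonlinear elliptic equations}, Comm. Pure Appl. Math. 34 (1981).

\bibitem[GNW92]{GNW} C.~Gui, W.-M.~Ni, and X.~Wang, \emph{On the stability and instability of positive steady states of a semilinear heat equation in $\R^n$}, Comm. Pure Appl. Math. 45 (1992).

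\bibitem[Guo02]{Guo} Z.~Guo, \emph{On the symmetry of positive solutions of the Lane-Emden equation with supercritical exponent}, Adv. Differential Equations 7 (2002).

\bibitem[HH16]{HH} R.~Haslhofer and O.~Hershkovits, \emph{Ancient solutions of the mean curvature flow}, Comm. Anal. Geom. 24 (2016).

\bibitem[HIMW19]{HIMW} D.~Hoffman, T.~Ilmanen, F.~Mart\'in, and B.~White, \emph{Graphical translators for mean curvature flow}, Calc. Var. Partial Differential Equations 58 (2019).

\bibitem[JL73]{JL} D.~Joseph and T.~Lundgren, \emph{Quasilinear Dirichlet problems driven by positive sources}, Arch. Rational Mech. Anal. 49 (1973).

\bibitem[LN93]{LiNi} Y.~Li and W.-M.~Ni, \emph{Radial symmetry of positive solutions of nonlinear elliptic equations in $\R^n$}, Comm. Partial Differential Equations 18 (1993).

\bibitem[Sim08]{Simon} L.~Simon, \emph{A general asymptotic decay lemma for elliptic problems}, Handbook of geometric analysis, No.~1, International Press, 2008.

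\bibitem[Tel06]{Tello} J.~I.~Tello, \emph{Stability of steady states of the Cauchy problem for the exponential reaction-diffusion equation}, J. Math. Anal. Appl. 324 (2006).

\bibitem[Wan93]{Wang} X.~Wang, \emph{On the Cauchy problem for reaction-diffusion equations}, Trans. Amer. Math. Soc. 337 (1993).

\bibitem[Whi03]{White} B.~White, \emph{The nature of singularities in mean curvature flow of mean-convex sets}, J. Amer. Math. Soc. 16 (2003).

\bibitem[Zou95]{Zou} H.~Zou, \emph{Symmetry of positive solutions of $\Delta u+u^p=0$ in $\R^n$}, J. Differential Equations 120 (1995).

\end{thebibliography}

\end{document}
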